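# Exponential mixing for the weakly damped nonlinear Schrödinger equation with degenerate white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing cubic Schrödinger equation on the circle, with arbitrarily small linear damping and white-in-time noise on only two Fourier modes, is exponentially mixing in the energy space. Exponential mixing for the weakly damped white-forced equation was open even for nondegenerate noise. We also prove it on $\mathbb T^2$ and $\mathbb T^3$, and for the focusing equation on the circle, for suitable smooth noises, including some of finite rank. In those cases finitely many Fourier modes give a stretched-exponential rate. The main tool is a quantitative Hörmander estimate in which the logarithm of the cost is linear in the length of the brackets.

## 1. Introduction

On $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ consider
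$$
du=F(u)\,dt+dZ,\qquad F(u)=i\Delta u-\gamma u-i\lambda|u|^2u,\qquad Z=\sum_{j\ge1}h_jW_j. \tag{1.1}
$$
Here $\gamma>0$ is arbitrary, and either $\lambda=1$ and $d\le3$, or $\lambda=-1$ and $d=1$. The $W_j$ are independent standard Brownian motions in $\mathbb C=\mathbb R^2$. We assume throughout that, for some $a>0$,
$$
|\hat h_j(k)|\le C\exp(-j^a-|k|^a). \tag{1.2}
$$
This includes every finite family of trigonometric polynomials.

### Known results

Odasso [O] proved exponential mixing for the complex Ginzburg–Landau equation when sufficiently many modes are forced. Equation (1.1) is the inviscid version of that problem: linear damping replaces the viscous terms, and there is no smoothing.

* Debussche and Odasso [DO] proved mixing at every polynomial rate on an interval, with sufficiently many forced modes. See also [GL].
* Nersesyan and Pan [NP] obtained polynomial mixing on the line. They note (September 2026) that "exponential mixing for the weakly damped equation remains open even on the torus".
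* Liu, Lu and Shi [LLS] proved mixing at every polynomial rate on $\mathbb T^3$, for saturating finite-rank noise, in the Wasserstein distances of $H^1$.
* For *bounded* noise on the circle, exponential mixing was proved by Chen, Xiang, Zhang and Zhao [CXZZ], and with two modes by Chen, Xiang and Zhang [CXZ].

### New results

Let $P_t$ be the Markov semigroup of (1.1) on $H^1$, and let $\mathcal W_p$ be the $p$-Wasserstein distance for the $H^1$ norm. We say that (1.1) *mixes with exponent $\beta$* if it has a unique invariant probability measure $\mu$ on $H^1$ and, for each $1\le p<\infty$, there are $c,C>0$ with
$$
\mathcal W_p(P_t(x,\cdot),\mu)\le C(1+\|x\|_{H^1})^C\,e^{-ct^\beta}\qquad(x\in H^1,\ t\ge0).
$$
Exponential mixing is the case $\beta=1$. Consider the following condition.

**(E)** For some $j_*$, the functions $h_1,\dots,h_{j_*}$ have no common zero, and $x\mapsto(h_j(x)\overline{h_l(x)})_{j,l\le j_*}$ is a smooth embedding of $\mathbb T^d$.

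It holds if the profiles include nonzero multiples of $e^{ik\cdot x}$ for all $k$ in a finite set whose differences generate $\mathbb Z^d$.

**Theorem 1.** *Let $\gamma>0$ be arbitrary.*

*(a) If $d=\lambda=1$ and (E) holds, then (1.1) mixes exponentially. In particular, this holds for $Z=\alpha_1W_1+\alpha_2e^{ix}W_2$ with any $\alpha_1,\alpha_2\neq0$.*

*(b) For every admissible $(d,\lambda)$ there is an explicit finite family of smooth profiles, independent of $\gamma$, for which (1.1) mixes exponentially. It also mixes exponentially for $Z=\sum_{k\in\mathbb Z^d}e^{-|k|^\alpha}e^{ik\cdot x}W_k$ when $\alpha>0$ is small.*

*(c) For every admissible $(d,\lambda)$, condition (E) implies mixing with an absolute exponent $\beta>0$.*

All three parts follow from one theorem. A *monomial of order $k$* is a product $h_{j_0}h_{j_1}\bar h_{j_2}\cdots h_{j_{2k-1}}\bar h_{j_{2k}}$.

**Definition.** The noise is *$\theta$-saturating* if the following holds for every $q$ and all large $N$. Each $e^{i\xi\cdot x}$ with $\xi\in\mathbb Z^d$, $|\xi|_\infty\le N$, is within $N^{-q}$ in $L^\infty$ of a finite complex linear combination of monomials of order at most $N^\theta$, whose coefficients have $\ell^1$ norm at most $\exp(N^\theta)$.

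**Theorem 2.** *Put $\theta_*=12/11$ if $d=\lambda=1$, and $\theta_*=1/3500$ otherwise. If the noise is $\theta$-saturating, $0<\beta\le1$ and $\beta\theta<\theta_*$, then (1.1) mixes with exponent $\beta$.*

Condition (E) gives every $\theta>1$, so part (a) rests on the inequality $12/11>1$. The number $1/3500$ is not optimized. We do not obtain $\beta=1$ for finitely many *Fourier modes* when $d\ge2$ or $\lambda=-1$. Also, [LLS] allows real Brownian motions and arbitrary smooth profiles, which we do not treat.

### Method

For an exponential rate at time $n$, one may discard only events of probability $e^{-cn}$. The remaining energy excursions are so large that the available bounds on the linearized flow are superexponential in $n$. We therefore let the number of controlled modes grow with time, and cancel all frequencies up to $N=n^b$ in the difference of two solutions. That difference is exponentially small, so we can afford any cost $e^{o(n)}$.

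Two estimates make this work.

1. A bracket of length $K$ costs only $n^{O(K)}$ (Section 3). Iterating Norris-type lemmas would give $n^{C^K}$. Thus two forced modes control $N$ modes at cost $\exp(N^{1+o(1)})$.
2. For $d=\lambda=1$, the frequencies above $n^b$ remain stable during the excursions as soon as $b>11/12$ (Section 4).

Several supporting ideas come from earlier work. The coupling and renewal scheme follows [O] and its predecessors. The regularized inverse is from [HM, KNS], and saturation for Schrödinger equations from [S]. Qualitative high-frequency stability appears in [CXZ, LLS]; we quantify it by normal forms in the spirit of [BIT]. Analyticity is propagated by an almost conservation law as in [T, DMT]. The passage to $H^1$ uses the energy-equation method of [B].

## 2. Preliminaries

The torus has normalized measure. We write $\|\cdot\|$ for the $L^2$ norm, $(\cdot,\cdot)$ for the Hermitian product and $\langle\cdot,\cdot\rangle$ for its real part. Derivatives and adjoints are taken over $\mathbb R$. The projection onto frequencies $|k|_\infty\le L$ is $\Pi_L$, and $Q_L=1-\Pi_L$.

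Until Section 7 we assume the hypotheses of Theorem 2. Choose $b,\nu$ with $\beta b\theta<\nu<1$, where $b>11/12$ if $d=\lambda=1$ and $b=3500$ otherwise. For an integer $n$ put
$$
M=n^\beta,\qquad N=\lceil M^b\rceil,\qquad \Xi=\exp(n^\nu).
$$
Statements involving $n$ are made for all sufficiently large $n$, with constants independent of $n$.

Beyond standard facts, we use two published theorems.

**Bourgain–Demeter** [BD, Theorem 2.4]. For $p\ge10/3$ and $\varepsilon>0$,
$$\|e^{it\Delta}\Pi_Lf\|_{L^p([0,1]\times\mathbb T^3)}\lesssim L^{3/2-5/p+\varepsilon}\|f\|.$$

**Carbery–Wright** [CW, Theorem 8]. A nonzero real polynomial $P$ of degree at most $K$ in finitely many independent standard Gaussians satisfies $\mathbb P(|P|\le\varepsilon\|P\|_2)\le CK\varepsilon^{1/K}$, with $C$ absolute. Consequently, for such polynomials and their $L^2$ limits,
$$
\mathbb P\big(|P|\ge(CK)^{-K}\|P\|_2\big)\ge\tfrac12. \tag{2.1}
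$$

### Local theory

Put $\kappa=1/20$. The case $p=7/2$ and Bernstein's inequality give
$$\|e^{it\Delta}f\|_{L^{7/2}([0,1];L^\infty)}\lesssim\|f\|_{H^{1-\kappa}}$$
on $\mathbb T^3$, hence on $\mathbb T^d$ for $d\le3$. On $I=[t_0,t_0+\ell]$, $\ell\le1$, define
$$
\|w\|_{S}=\inf_{w=w_1+w_2}\Big(\|w_1(t_0)\|_{H^1}+\|(\partial_t-i\Delta)w_1\|_{L^1H^1}+\|w_2\|_{C(I;H^3)}\Big).
$$
For a Fourier multiplier $T$ let $[T]=\sup_k\langle k\rangle^{-\kappa}|T(k)|$. The Duhamel formula and the Leibniz rule give
$$
\|w\|_{L^\infty H^1}\le\|w\|_S,\qquad \|Tw\|_{L^2L^\infty}\lesssim\ell^{1/5}[T]\|w\|_S,\qquad
\|w\overline{w'}w''\|_{L^1H^1}\lesssim\ell^{2/5}\|w\|_S\|w'\|_S\|w''\|_S. \tag{2.2}
$$

A *weight of width* $\sigma\in[0,1]$ is one of the multipliers
$$m(k)=\prod_l\cosh(\sigma k_l),\qquad m(k)=\prod_l(1+i\sigma k_l).$$
Both commute with conjugation. The function $w=mu$ solves
$$
dw=(F(w)+G(w))\,dt+dZ',\qquad Z'=mZ,\qquad G(w)=-i\lambda\big(m(|u|^2u)-|w|^2w\big). \tag{2.3}
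$$
We have the identities
$$
\frac{\cosh(s_1+s_2+s_3)}{\prod\cosh s_j}=1+\sum_{j<l}\tanh s_j\tanh s_l,\qquad
\frac{1+s_1+s_2+s_3}{\prod(1+s_j)}=1-\frac{\sum_{j<l}s_js_l+s_1s_2s_3}{\prod(1+s_j)}.
$$
They show that $G$ is a finite linear combination of terms $(T_1w)(T_2\bar w)(T_3w)$. All three symbols are bounded by $1$, and at least two are bounded by $\sigma|k|$. Hence
$$
\|G(w)\|_{L^1H^1}\lesssim\sigma^\kappa\ell^{2/5}\|w\|_S^3. \tag{2.4}
$$

Suppose $\|w(t_0)\|_{H^1}+\sup_I\|Z'-Z'(t_0)\|_{H^3}\le A$, with $A\ge1$ and $\ell\le cA^{-5}$. By contraction, (2.3) has a unique solution in $S$, and $\|w\|_S\lesssim A$. It depends in a Lipschitz way on the initial value and on $Z'\in C(I;H^3)$. The case $\sigma=0$ is (1.1), and by uniqueness the solutions for different weights correspond to one another.

### Energy estimates

Let
$$\mathcal H(u)=\tfrac12\|u\|_{H^1}^2+\tfrac\lambda4\|u\|_{L^4}^4+C_*\|u\|^6,\qquad V=1+\mathcal H.$$
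For $\lambda=1$ take $C_*=0$ and $r=4$. For $\lambda=-1$ take $r=6$, and use the Gagliardo–Nirenberg inequality to choose $C_*$ with $\|u\|_{L^4}^4\le\frac12\|u\|_{H^1}^2+C_*\|u\|^6$.

The undamped, unforced equation conserves $\mathcal H$. Moreover $\mathcal H\gtrsim\|u\|_{H^1}^2+\|u\|_{L^4}^4+\|u\|^r$, and
$$
D\mathcal H(u)u\ge\mathcal H(u),\qquad |D\mathcal H(u)h|\lesssim V^{1-1/r}\|h\|_{H^2},\qquad |D^2\mathcal H(u)(h,h)|\lesssim V^{1-2/r}\|h\|_{H^2}^2.
$$
Put $Y=V^{2/r}$, so that $\|u\|_{H^1}\lesssim Y^{3/2}$.

Consider (2.3) with any noise $Z'=\sum_j\int g_j(t)\,dW_j$, where the $g_j$ are deterministic and $\sum_j\|g_j(t)\|_{H^3}\le C_0$. Itô's formula gives
$$
dY\le\big(-cY+C+CV\|G\|_{H^1}\big)dt+d\mathfrak m,\qquad d\langle\mathfrak m\rangle\le CY\,dt, \tag{2.5}
$$
with $\mathfrak m$ a local martingale. To justify it, apply the formula to $\Pi_Lw$ and let $L\to\infty$ using (2.2).

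For $G=0$ this yields global existence (see also [CM]). With the local theory it gives the Feller property on $H^1$. It also gives, for $p\ge1$,
$$
P_tV^p\le e^{-c_pt}V^p+C_p. \tag{2.6}
$$

**Lemma 3.** *Let $\sigma\le n^{-500}$, and let $w$ solve (2.3), with noise as above, from a time $t_0\in[0,n]$ at which $\|w(t_0)\|_{H^1}\le1$. There is a constant $C_1$ such that, with probability at least $1-e^{-M}$, on $[t_0,n+1]$,*
$$
Y(w)\le C_1M,\qquad \int Y(w)\,dt\le C_1n,\qquad \|Z'(t)-Z'(s)\|_{H^3}\le C_1M^{1/2}|t-s|^{9/20}\quad(|t-s|\le1). \tag{2.7}
$$

Wherever the first and third bounds hold, we have $\|w\|_{H^1}\le M^2$, and $\|w\|_S\lesssim M^2$ on intervals of length at most $M^{-11}$. On intervals of length at most $1$ we therefore have
$$
\|Tw\|_{L^2L^\infty}\le M^8[T]. \tag{2.8}
$$

*Proof.* By the theorems of Kolmogorov and Fernique, the third bound fails with probability at most $Cne^{-cC_1^2M}$.

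Let $A(t)=C\int_{t_0}^tV\|G\|_{H^1}$, with $C$ as in (2.5). Stop when $A=1$, $Y=C_1M$ or $t=n+1$. By (2.5), for small $\eta>0$ the stopped process $e^{\eta(Y-A)}-Ct$ is a supermartingale. So $Y$ reaches $C_1M$ by the stopping time with probability at most $Cne^{-\eta C_1M}$. If the third bound holds, (2.4) gives $A\lesssim nM^{20}\sigma^\kappa=o(1)$ up to the stopping time, so $A$ does not reach $1$. This proves the first bound.

Finally, for small $\eta$, (2.5) gives $\frac c2\int Y\le Cn+\mathfrak m-\eta\langle\mathfrak m\rangle$. The second bound follows from $\mathbb P(\sup(\mathfrak m-\eta\langle\mathfrak m\rangle)>s)\le e^{-2\eta s}$ and $M\le n$. ∎

**Lemma 4.** *Let $\mathfrak B$ be a ball about $0$ in $H^1$. Drive two solutions from $x,y$ by the same noise. The first integer time $\vartheta$ at which both lie in $\mathfrak B$ satisfies $\mathbb Ee^{c\vartheta}\le2(V(x)+V(y))^{1/2}$ for all $0<c\le c(\mathfrak B)$.*

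*Proof.* Let $\mathcal V=V(x)+V(y)$. By (2.6), its expectation at any large integer time $T$ is at most $\mathcal V/4+C'$.

Without noise, $\mathcal H$ decays exponentially. Also, $Z$ stays in any given neighbourhood of $0$ in $C([0,T];H^3)$ with positive probability. So for large $T$ the local theory gives $p\in(0,1)$ such that, starting from $\{\mathcal V\le4C'\}$, both solutions lie in $\mathfrak B$ at time $T$ with probability at least $p$.

The time-$T$ kernel, killed on entering $\mathfrak B^2$, therefore maps $\mathcal V+2C'/p$ to at most a fixed fraction of itself. Thus $\mathbb Ee^{c'\vartheta}\le C\mathcal V$ for some $c'>0$, and Jensen's inequality finishes the proof. ∎

## 3. Controlling the low frequencies

### A quantitative Hörmander lemma

Let $H,H'$ be Euclidean spaces and $W$ a standard Brownian motion in $H'$. Consider a non-explosive equation in $H$,
$$du=(\mathcal Au+\mathcal T(u,u,u))\,dt+B\,dW,\qquad u(0)=x,$$
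with $\mathcal A,B$ linear and $\mathcal T$ trilinear. Let $J_t=\partial u(t)/\partial x$. Let $\Phi_t$ be the local flow of $\dot f=\mathcal T(f,f,f)$, and let $X_k(f,h)$ be the coefficient of $t^k$ in $D\Phi_t(f)^{-1}h$.

**Lemma 5.** *Let $R$ exceed a large absolute constant. Suppose that $\dim H'$, $|x|$ and the norms of $\mathcal A,\mathcal T,B$ are at most $R$. Let $k,K$ be integers with $0\le k\le K$ and $1\le K\le R$. Suppose $|\varphi|\le2$, $|z|,|z'|\le1$ and*
$$|\langle\varphi,X_k(Bz,Bz')\rangle|\ge R^{-K}.$$
*Then, for $0<r_0\le R^{-20}$,*
$$
\mathbb P\Big(\sup_{t\le r_0^2}|\langle\varphi,J_t^{-1}Bz'\rangle|\ge r_0^{5K}\Big)\ge\tfrac14.
$$

*Proof.* In this proof $F$ denotes the drift and $C$ is absolute.

*Step 1: expansion.* By Brownian scaling, $\langle\varphi,J_{r^2}^{-1}Bz'\rangle$ has the law of $y(r,W)=\langle\varphi,\mathcal J(1)Bz'\rangle$, where
$$
u(s)=x+rBW(s)+r^2\int_0^sF(u),\qquad \mathcal J(s)=1-r^2\int_0^s\mathcal J\,DF(u).
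$$
The event $\sup_{[0,1]}|W|\le R$ has probability at least $1-1/R$. On it, Picard iteration in the complexified space shows that $y$ is holomorphic for $|r|\le R^{-4}$ and bounded there by $CR$.

Write $y=\sum_lr^ly_l(W)$ and $p_r=\sum_{l\le8K}r^ly_l$. On the same event, Cauchy's estimate gives
$$
|y-p_r|\le CR(r_0R^4)^{8K+1}\le r_0^{5K}\qquad(0\le r\le r_0). \tag{3.1}
$$

Each $y_l$ is a finite sum of iterated time integrals. A term with $j$ integrations and $p$ factors $BW$ has $l=2j+p$. It also has $p\le2j$, since each integration adds at most two factors. So $y_l$ is a polynomial in $W$ of degree at most $l/2$.

Let $\Theta(W)$ be the homogeneous part of degree $2k$ in $y_{4k}$. It consists exactly of the terms with $k$ integrations that contain neither $\mathcal A$ nor $x$. On the constant path $W\equiv z$ it therefore equals $\langle\varphi,X_k(Bz,Bz')\rangle$.

*Step 2: a lower bound in $L^2$.* Put $\omega_\epsilon(s)=z\min(1,s/\epsilon)$ for $0<\epsilon\le1$. Split each of the $k$ integration variables at $\epsilon$ and rescale. This shows that $\Theta(\omega_\epsilon)$ is a polynomial in $\epsilon$ of degree at most $k$. Its value at $0$ is the value of $\Theta$ on the constant path. By Chebyshev's extremal inequality,
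$$|\Theta(\omega_\epsilon)|\ge(CR)^{-K}\quad\text{for some }\epsilon\in[1/2,1].$$
This path has Cameron–Martin norm at most $\sqrt2$.

The coefficient of $s^{2k}$ in $\mathbb E\,y_{4k}(W+s\omega_\epsilon)$ is $\Theta(\omega_\epsilon)$. Expanding the Cameron–Martin density in Hermite polynomials bounds this coefficient by $2^k\|y_{4k}\|_2/\sqrt{(2k)!}$. Hence $\|y_{4k}\|_2\ge(CR)^{-K}$.

The coefficients of a polynomial of degree at most $8K$ are bounded by $C^K$ times its maximum on $[0,1]$. By duality this also holds for $L^2$-valued polynomials. So there is a deterministic $r\in[0,r_0]$ with
$$\|p_r\|_2\ge(CR)^{-K}r_0^{4K}.$$

*Step 3: anti-concentration.* By Riemann approximation, $p_r$ is an $L^2$ limit of Gaussian polynomials of degree at most $4K$. By (2.1), with probability at least $1/2$,
$$|p_r|\ge(CR)^{-5K}r_0^{4K}\ge2r_0^{5K}.$$
Combine this with (3.1). ∎

### Application to the Schrödinger equation

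Define
$$
\Lambda=\lceil n^{3/a}\rceil,\qquad\sigma=n^{-500}\Lambda^{-1},\qquad\Gamma=\lceil n^3N/\sigma\rceil,\qquad R=\Gamma^4,\qquad\tau=R^{-4}.
$$
These numbers and their inverses are bounded by powers of $n$. Let $m_n$ be the cosh weight of width $\sigma$. Put $h_j^n=1_{j\le\Lambda}\Pi_\Lambda h_j$, and $Bz=\sum_jz_jh_j^n$ for $z\in\mathbb C^\Lambda$. By (1.2),
$$
\sum_j\|h_j-h_j^n\|_{H^3}\le e^{-n^2}. \tag{3.2}
$$

Fix $x$ with $\|m_nx\|_{H^1}\le n^2$. Let $\omega:[0,\tau]\to\mathbb C^\Lambda$ be continuous, with $\omega(0)=0$ and $\|\omega\|_\infty\le1$. Solve $du=F(u)dt+B\,d\omega$ from $x$, and let $J_t$ be the linearized flow. Define
$$
\mathcal Cg=\int_0^\tau J_t^{-1}Bg(t)\,dt,\qquad g\in L^2(0,\tau;\mathbb C^\Lambda).
$$
To first order, the perturbation $x\to x+v$, $\omega\to\omega+\int_0^\cdot g$ changes $u(\tau)$ by $J_\tau(v+\mathcal Cg)$.

Consider the Banach algebra with norm $|f|_\sigma=\sum_ke^{\sigma|k|_1/2}|\hat f(k)|$. We have $|x|_\sigma\lesssim\sigma^{-d/2}n^2=o(R)$. Picard iteration gives $|u(t)|_\sigma\le R$ on $[0,\tau]$. It also shows that $J_t^{\pm1}$ has norm at most $2$ on this algebra and on $L^2$. As an operator into $L^2$, $\mathcal C$ has norm at most $1$ and is $1$-Lipschitz in $\omega$.

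The same bounds hold for the Galerkin system on $H=\Pi_\Gamma L^2$, started at $\Pi_\Gamma x$. Call its operator $\mathcal C_\Gamma$. Since $|Q_\Gamma f|_0\le e^{-n^3/2}|f|_\sigma$, Gronwall's inequality in the norm $|\cdot|_0$ gives
$$
\|\mathcal C-\mathcal C_\Gamma\|\le e^{-n^2}. \tag{3.3}
$$

**Proposition 6.** *There is a deterministic space $\mathcal U\subset L^2(0,\tau;\mathbb C^\Lambda)$, of real dimension at most $\Xi$, with the following property. Let $\|m_nx\|_{H^1}\le n^2$, let $\omega$ be Brownian, and restrict $\mathcal C$ to $\mathcal U$. With probability at least $1-e^{-n}$, we have $\|\omega\|_\infty\le1$ and*
$$
\|\Pi_N\varphi\|\le\Xi\,\|\mathcal C^*\varphi\|+\tau^2\|\varphi\|\qquad\text{for all }\varphi\in L^2. \tag{3.4}
$$

*Proof.* We work with the Galerkin system. It is non-explosive by Itô's formula for the mass, it satisfies the size conditions of Lemma 5, and $\dim H\le R$. Put $K=\lceil20N^\theta\rceil$, and note that $N^\theta\le n$.

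*Step 1: brackets.* We claim that every $\varphi\in H$ with $\|\varphi\|\le2$ and $\|\Pi_N\varphi\|\ge\tau^2/8$ satisfies the hypothesis of Lemma 5 for some $k,z,z'$.

Some Fourier coefficient of $\Pi_N\varphi$ has modulus at least $\tau^3$. Apply saturation with $q$ so large that $N^{-q}\le\tau^4$, and then use (3.2). We obtain $k\le N^\theta$ and indices with
$$
\big|\big(\varphi,\,h^n_{j_0}h^n_{j_1}\overline{h^n_{j_2}}\cdots\overline{h^n_{j_{2k}}}\big)\big|\ge\tau^4e^{-N^\theta}.
$$
Let $f=(2k)^{-1}\sum_{l=1}^{2k}e^{is_l}h^n_{j_l}$, or $f=0$ if $k=0$. Then $f=Bz$ with $|z|\le1$. The coefficient of $e^{i(s_1-s_2+\dots-s_{2k})}$ in $|f|^{2k}h^n_{j_0}$ is $(k!)^2(2k)^{-2k}$ times the monomial above. So for some choice of the $s_l$,
$$|(\varphi,|f|^{2k}h^n_{j_0})|\ge(2k)^{-2k}\tau^4e^{-N^\theta}.$$

Since $\Gamma\ge(2k+1)\Lambda$, the Galerkin projection does not affect $X_k(Bz,Bz')$. We may thus compute with $\Phi_t(f)=e^{-i\lambda t|f|^2}f$, for which
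$$
D\Phi_t(f)^{-1}h=(1+i\lambda t|f|^2)e^{i\lambda t|f|^2}h+i\lambda tf^2e^{-i\lambda t|f|^2}\bar h.
$$
Consequently
$$
X_k(f,h)+X_k(if,h)=2(i\lambda)^k\,\frac{k+1}{k!}\,|f|^{2k}h.
$$
Take for $h$ a suitable unimodular multiple of $h^n_{j_0}$. One of the two terms on the left then has real pairing with $\varphi$ of modulus at least $(2k)^{-3k}\tau^4e^{-N^\theta}\ge R^{-K}$. This proves the claim.

*Step 2: one covector.* Let $\Sigma=\{\varphi\in H:\|\varphi\|=1,\ \|\Pi_N\varphi\|\ge\tau^2/4\}$ and fix $\varphi\in\Sigma$. The process $\varphi(t)=(J_t^{-1})^*\varphi$ is adapted. As long as $|\omega|\le1$, we have $\|\varphi'(t)\|\lesssim R^3$. So Step 1 applies to $\varphi(t)$ for $t\le\tau^3$.

Divide $[0,\tau^3]$ into $R^{40}$ intervals of length $r_0^2$, where $r_0=R^{-26}$. Put $\delta=r_0^{5K}$. Apply Lemma 5 on each interval, conditionally on the past. This gives
$$
\mathbb P\Big(\|\omega\|_\infty\le1,\ \sup_{t\le\tau}|B^*\varphi(t)|<\delta\Big)\le(3/4)^{R^{40}}.
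$$

*Step 3: all covectors.* The set $\Sigma$ has a $\delta/(8R)$-net with at most $(24R/\delta)^R\le e^{R^2}$ points. Also $\mathbb P(\|\omega\|_\infty>1)\le e^{-n}/2$. Hence, with probability at least $1-e^{-n}$, we have $\|\omega\|_\infty\le1$ and
$$\sup_{t\le\tau}|B^*\varphi(t)|\ge\delta/2\quad\text{for all }\varphi\in\Sigma.$$

Let $\mathcal U$ be the space of step functions on the partition of $[0,\tau]$ with mesh $\delta R^{-6}$. The function $B^*\varphi(\cdot)$ is $R^5$-Lipschitz. So its orthogonal projection onto $\mathcal U$, which is $\mathcal C_\Gamma^*\varphi$, has norm at least $\delta^2$. Therefore, for all $\varphi\in L^2$,
$$
\|\Pi_N\varphi\|\le\delta^{-2}\|\mathcal C_\Gamma^*\varphi\|+\tfrac14\tau^2\|\varphi\|.
$$
Finally, $\dim\mathcal U\le\delta^{-2}=R^{260K}\le\Xi$, because $\beta b\theta<\nu$. Now (3.3) gives (3.4). ∎

**Corollary 7.** *Let $\|m_nx\|_{H^1}\le n^2$ and $\Xi^7\|v\|\le1$. There is $g=g(x,v,\omega)\in\mathcal U$, jointly measurable, such that:*

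1. *$\|g\|\le\Xi^5\|v\|$;*
2. *on the event of Proposition 6, $\|\mathcal Cg+\Pi_Nv\|\le\sqrt2\,\tau^2\|v\|$;*
3. *for Brownian $\omega$, the law of $\omega+\int_0^\cdot g$ has a density with respect to Wiener measure, and their total variation distance is at most $\Xi^7\|v\|$.*

*Proof.* Put $\alpha=\tau^4\Xi^{-2}$, $\psi=(\mathcal C\mathcal C^*+\alpha)^{-1}\Pi_Nv$ and $g=-\mathcal C^*\psi$. Here $\mathcal C$ is evaluated at $\omega/\max(1,\|\omega\|_\infty)$. The norm of $g$ and its Lipschitz constant in $\omega$ are at most $6\alpha^{-2}\|v\|\le\varkappa:=\Xi^5\|v\|$.

We have $\mathcal Cg+\Pi_Nv=\alpha\psi$. Under (3.4),
$$
\|\mathcal C^*\psi\|^2+\alpha\|\psi\|^2=\langle v,\Pi_N\psi\rangle\le\sqrt2\,\Xi\|v\|\big(\|\mathcal C^*\psi\|^2+\alpha\|\psi\|^2\big)^{1/2}.
$$
This proves (2).

For (3), write $\omega=\int_0^\cdot\xi+\omega^\perp$, where $\xi$ is a standard Gaussian in $\mathcal U$, independent of $\omega^\perp$. For fixed $\omega^\perp$, the map $\xi\mapsto\xi+g$ is a bi-Lipschitz bijection with Jacobian $1+O(\Xi\varkappa)$. By change of variables, the total variation distance is at most
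$$
\mathbb E\big|e^{-\langle\xi,g\rangle-\|g\|^2/2}\det(1+D_\xi g)-1\big|\lesssim\Xi\varkappa.\qquad∎
$$

## 4. Stability of the high frequencies

Fix a large integer $n_0$. Define the *reference solution* $u$ on $[n_0,\infty)$ by
$$
u(n_0)=0,\qquad du=F(u)\,dt+dZ^\flat,\qquad dZ^\flat=\sum_jh_j^n\,dW_j\ \text{ on }[n,n+1].
$$
Set $Z^\flat=0$ up to time $n_0$. Since $\sigma\Lambda\le1$, Lemma 3 applies to both $(u,Z^\flat)$ and $(m_nu,m_nZ^\flat)$ on $[n_0,n+1]$, with constants independent of $n_0$.

Divide each $[n,n+1]$ into *steps* of length $\tau=\tau_n$. Let $J_I$ be the linearized flow along $u$ across a step $I$.

**Proposition 8.** *There are deterministic $\eta_n\to0$ with the following property. Suppose that $(u,Z^\flat)$ satisfies (2.7) on $[n_0,t_1]$, where $n<t_1\le n+1$. Then there are norms $|\cdot|_t$ on $L^2$ and a function $\rho\ge0$ on $[n,t_1]$ such that*
$$
e^{-\eta_n}\|v\|\le|v|_t\le e^{\eta_n}\|v\|,\qquad\int_n^{t_1}\rho\le\eta_n\Big(1+\int_n^{t_1}Y(u)\Big),
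$$
*and, for each step $I=[s,s+\tau]\subset[n,t_1]$,*
$$
|J_IQ_Nv|_{s+\tau}\le\exp\Big(\int_I(\rho-\gamma)\Big)|v|_s.
$$

*Proof.* Put $U=1+\|u\|_\infty$. By (2.2) and (2.8),
$$\int_IU^2\le\tau^{1/3},\qquad\int_n^{t_1}U^2\lesssim M^{16}.$$
Let $v(t)$ solve the linearized equation on $I$ with $\Pi_Nv(s)=0$, and put $w=Q_Nv$. By Duhamel's formula, $\|\Pi_Nv\|\lesssim(\int_IU^2)\|w\|$ on $I$. Moreover
$$
w_t=i\Delta w-\gamma w+f,\qquad f=-i\lambda Q_N(2|u|^2v+u^2\bar v),\qquad\|f\|\lesssim U^2\|w\|.
$$
Since the potential $2|u|^2$ is real,
$$
\frac d{dt}\|w\|^2=-2\gamma\|w\|^2+2\lambda\operatorname{Im}\int u^2\bar w^2+O(\tau^{1/3}U^2\|w\|^2).
$$

We shall construct a quadratic form $\mathfrak b_t$ on the range of $Q_N$, with $|\mathfrak b_t(w)|\le o(1)\|w\|^2$, such that
$$
\frac d{dt}\mathfrak b_t(w)=-2\gamma\mathfrak b_t(w)-2i\int u^2\bar w^2+O(\rho_0\|w\|^2),\qquad\int_n^{t_1}\rho_0\le o(1)\Big(1+\int_n^{t_1}Y\Big). \tag{4.1}
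$$
Gronwall's inequality then proves the proposition, with
$$
|v|_t^2=\|v\|^2-\lambda\operatorname{Re}\mathfrak b_t(Q_Nv),\qquad\rho=C(\rho_0+\tau^{1/3}U^2).
$$
The term $\tau^{1/3}U^2$ also absorbs $\|\Pi_Nv(s+\tau)\|^2$. The identities below hold in integrated form, by Fourier truncation.

To differentiate $u$ in time we smooth the noise. Put
$$Z_*(t)=\epsilon^{-1}\int_{t-\epsilon}^tZ^\flat,\qquad u_*=u-Z^\flat+Z_*.$$
Then
$$
\partial_tu_*=F(u)+\dot Z_*,\qquad\|u-u_*\|_{H^3}\lesssim M^{1/2}\epsilon^{9/20},\qquad\|\dot Z_*\|_{H^3}\lesssim M^{1/2}\epsilon^{-11/20}. \tag{4.2}
$$

**The case $d=\lambda=1$.** Here $Y=V^{1/2}$ and $\|u\|_{H^1}\lesssim Y$. Also
$$
U^3\lesssim1+\int|u|^3+\int|u|^2|u_x|\lesssim Y^2.
$$
Take $\epsilon=M^{-2}$ and $L=M^{b-1/12}\le N/2$. By (4.2), $\|u-u_*\|_{H^3}\lesssim M^{-2/5}$, and
$$\partial_tu_*=i\Delta u_*+f_*,\qquad\|f_*\|_\infty\lesssim U^3+M^{8/5}.$$

For symbols $\alpha,\alpha'$ define
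$$
\mathcal L_{\alpha,\alpha'}(f_1,f_2,f_3,f_4)=\sum_{k_1+k_2=k_3+k_4}\alpha(k_1-k_3)\,\alpha'(k_1-k_4)\,\hat f_1(k_1)\hat f_2(k_2)\overline{\hat f_3(k_3)\hat f_4(k_4)}.
$$
Let $\chi(p)=\chi_0(p/L)$, where $0\le\chi_0\le1$ is smooth, supported in $[-1,1]$, and equal to $1$ near $0$. Put
$$
\alpha(p)=\frac{1-\chi(p)}p,\qquad\mathfrak b_t(w)=\mathcal L_{\alpha,\alpha}(u_*,u_*,w,w).
$$
The function $(1-\chi_0(p))/p$ lies in $H^1(\mathbb R)$. Hence $\alpha(p)=\int_{\mathbb R}e^{ipy}\check\alpha(y)\,dy$ with $\|\check\alpha\|_{L^1}\lesssim L^{-1}$. We can write
$$
\mathcal L_{\alpha,\alpha}=\iiint f_1(x+y+z)f_2(x)\overline{f_3(x+y)f_4(x+z)}\,\check\alpha(y)\check\alpha(z)\,dx\,dy\,dz,
$$
and therefore
$$
|\mathcal L_{\alpha,\alpha}|\lesssim L^{-2}\|f_1\|_\infty\|f_2\|_\infty\|f_3\|\|f_4\|. \tag{4.3}
$$
In particular, $|\mathfrak b_t(w)|\lesssim M^{4/3}L^{-2}\|w\|^2=o(1)\|w\|^2$.

On the summation set,
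$$k_1^2+k_2^2-k_3^2-k_4^2=2(k_1-k_3)(k_1-k_4).$$
So the Laplacians contribute $-2i\mathcal L_{1-\chi,1-\chi}(u_*,u_*,w,w)$ to the derivative of $\mathfrak b_t(w)$. By (4.3), the terms $f_*$ and $f$ contribute $O(L^{-2}(U^4+M^{8/5}U)\|w\|^2)$.

The difference between $\mathcal L_{1-\chi,1-\chi}(u_*,u_*,w,w)$ and $\int u_*^2\bar w^2$ involves only terms with $|k_1-k_3|\le L$ or $|k_1-k_4|\le L$. Since $|k_3|,|k_4|>N$, these terms have $|k_1|,|k_2|>N/2$. Apply the Cauchy–Schwarz inequality for each value of the small difference. The total is at most
$$CL\|Q_{N/2}u_*\|^2\|w\|^2\lesssim LN^{-2}Y^2\|w\|^2.$$
Replacing $u_*^2$ by $u^2$ costs $O(M^{-2/5}U\|w\|^2)$.

Thus the identity in (4.1) holds with
$$
\rho_0=M^{-2/5}U+\frac{LY^2}{N^2}+\frac{U^4+M^{8/5}U}{L^2}\lesssim Y\Big(M^{-2/5}+\frac{LM}{N^2}+\frac{M^{5/3}}{L^2}\Big).
$$
Here we used $U\lesssim Y^{2/3}$ and $Y\lesssim M$. The last bracket tends to zero because $b>11/12$.

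**The other cases.** Take $L=M^{500}$ and $\epsilon=1/L$, so that $N\ge L^7$. Put
$$\psi=(\Pi_Lu_*)^2,\qquad\mathfrak b_t(w)=\int\psi\,\bar w\,\Delta^{-1}\bar w.$$
We have $\|F(u)\|_{H^{-1}}\lesssim M^6$. So (4.2) and Bernstein's inequality give $\|\psi\|_{W^{2,\infty}}+\|\psi_t\|_\infty\lesssim L^6$. In particular $|\mathfrak b_t(w)|\lesssim L^6N^{-2}\|w\|^2$.

After integration by parts, the Laplacians contribute $-2i\int\psi\bar w^2+O(L^6N^{-1}\|w\|^2)$. Hence the identity in (4.1) holds with
$$\rho_0=\|u^2-\psi\|_\infty+L^6N^{-1}U^2.$$
By (2.8), applied with $T=1,\Pi_L,Q_L$, and by (4.2), we get $\int_n^{t_1}\rho_0\lesssim M^{16}L^{-\kappa}=M^{-9}$. ∎

## 5. The coupling

Let $\mathfrak B=\{\|x\|_{H^1}\le e^{-\gamma n_0}\}$ and take $x^1,x^2\in\mathfrak B$. We construct solutions $u^1,u^2$ of (1.1), starting from these points at time $n_0$. They are driven by Wiener processes $W^1,W^2$, with noises $Z^1,Z^2$. Both try to follow the reference solution $u$, which is driven by $W$. Write $v^\iota=u^\iota-u$ for $\iota=1,2$.

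Consider a step $I=[s,s+\tau]\subset[n,n+1]$, and suppose that no earlier step has failed, in the sense defined below. Let $\omega$ consist of the first $\Lambda$ coordinates of $W(s+\cdot)-W(s)$. For the corresponding increments of $W^\iota$ we propose
$$
\omega+\int_0^\cdot g(u(s),v^\iota(s),\omega).
$$
Corollary 7 applies here. Indeed $\|m_nu(s)\|_{H^1}\le n^2$ by condition (F1) below and $m_n\le m_{n-1}$, and $\Xi^7\|v^\iota(s)\|\le1$ by induction in Lemma 9.

We correct the proposal by a maximal coupling. If its law has density $\varrho$ with respect to Wiener measure, accept it with probability $\min(1,1/\varrho)$. If it is rejected, resample from the normalized density $(1-\varrho)_+$. For the coordinates $j>\Lambda$, use the increments of $W$. After a failure, use the increments of $W$ for all coordinates.

Conditionally on the whole past, the increments of $W^\iota$ on each step have Wiener law. Thus $u^\iota$ has the law of a solution of (1.1), and it has the Markov property at endpoints of steps with respect to the joint past.

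The step *fails* if one of the following occurs.

* **(F1)** One of the pairs $(u,Z^\flat)$, $(m_nu,m_nZ^\flat)$, $(u^1,Z^1)$, $(u^2,Z^2)$ violates (2.7), with the current $n$, on $[n_0,s+\tau]$.
* **(F2)** The event of Proposition 6 does not occur.
* **(F3)** A proposal is rejected.
* **(F4)** For some $\iota$, the remainder $\zeta^\iota=\sum_j(h_j-h_j^n)(W_j^\iota-W^\iota_j(s))$ has $\sup_I\|\zeta^\iota\|_{H^3}>e^{-n^2/2}$.

Let $\varsigma\le\infty$ be the right endpoint of the first failed step.

**Lemma 9.** *Let $n_0$ be large. At every endpoint $t<\varsigma$ of a step, $\|v^\iota(t)\|\le e^{-\gamma t/2}$. On every step in $[n,n+1]$ that ends before $\varsigma$, $\sup\|v^\iota\|\le e^{-\gamma n/3}$. Moreover, with $c_1,C$ independent of $n_0$,*
$$
\mathbb P(n<\varsigma\le n+1)\le Ce^{-c_1n^\beta}. \tag{5.1}
$$

*Proof.* We argue by induction over the steps, and drop $\iota$ from $v$ and $\zeta$. On a successful step,
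$$
dv=(DF(u)v+\mathcal N+Bg)\,dt+d\zeta,\qquad|\mathcal N|\lesssim(|u|+|u^\iota|)|v|^2.
$$
Since $\int_I(\|u\|_\infty^2+\|u^\iota\|_\infty^2)\le1$, Gronwall's inequality and the induction hypothesis give
$$
\sup_I\|v\|\le\varepsilon:=C\big(\Xi^5\|v(s)\|+e^{-n^2/2}\big)\le e^{-\gamma n/3}.
$$
Split $v$ at frequency $\varepsilon^{-1/2}$. Bernstein's inequality and (2.8) give $\|v\|_{L^2L^\infty}\lesssim M^8\varepsilon^{\kappa/2}$. Hence
$$
\|\mathcal N\|_{L^1L^2}\lesssim M^{16}\varepsilon^{1+\kappa/2}=o(\tau^2)\big(\|v(s)\|+e^{-n^2/2}\big).
$$
Duhamel's formula and Corollary 7(2) now yield
$$
\|v(s+\tau)-J_IQ_Nv(s)\|\le4\tau^2\|v(s)\|+e^{-n^2/3}.
$$

Iterate this within $[n,n+1]$ using Proposition 8. At endpoints $t<\varsigma$ in this interval,
$$
\|v(t)\|\le\exp\Big(-\gamma(t-n)+\eta+\eta\int_n^tY(u)\Big)\big(\|v(n)\|+e^{-n^2/4}\big),
$$
where $\eta=\eta(n_0)\to0$ as $n_0\to\infty$. Now iterate in $n$ and use $\int_{n_0}^tY(u)\le C_1t$. For large $n_0$,
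$$
\|v(t)\|\le e^{-\gamma t+C\eta t}\Big(1+\sum_{n\ge n_0}e^{\gamma n-n^2/4}\Big)\le e^{-\gamma t/2}.
$$
This closes the induction.

We bound (F1) by Lemma 3, (F2) by Proposition 6, (F3) by Corollary 7(3), and (F4) by (3.2) and Markov's inequality. The probability in (5.1) is therefore at most
$$4e^{-M}+\tau^{-1}\big(2\Xi^7e^{-\gamma n/2}+Ce^{-n}\big).$$
Since $\Xi=e^{o(n)}$, this proves (5.1). ∎

## 6. Proof of Theorem 2

### Renewal

Let $f$ be $1$-Lipschitz for the $L^2$ norm, with $|f|\le1$. Put
$$
d_t(x,y)=|P_tf(x)-P_tf(y)|,\qquad\varpi(t)=e^{ct^\beta},\qquad S_T=\sup_{t\le T}\ \sup_{x,y\in\mathfrak B}\varpi(t)d_t(x,y)<\infty.
$$
The function $\varpi$ is submultiplicative. Write $\varsigma'=\varsigma-n_0$ and $\mathcal V_\varsigma=V(u^1(\varsigma))+V(u^2(\varsigma))$.

Summing (2.6) over the endpoints of steps in $(n,n+1]$ gives $\mathbb E[\mathcal V_\varsigma;\,n<\varsigma\le n+1]\le C/\tau_n$. By (5.1) and the Cauchy–Schwarz inequality, we can fix $n_0$ so that, for all $c\le c_1/4$,
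$$
\mathbb E\big[\varpi(\varsigma')\mathcal V_\varsigma^{1/2};\,\varsigma<\infty\big]\le C\sum_{n\ge n_0}\varpi(n+1)\,\tau_n^{-1/2}e^{-c_1n^\beta/2}\le\tfrac14. \tag{6.1}
$$
Next fix $c\le\min(c_1/4,\gamma/3,c(\mathfrak B))$. The strong Markov property at the time $\vartheta$ of Lemma 4 gives, for all $x,y\in H^1$ and $t\le T$,
$$
\varpi(t)d_t(x,y)\le(2+S_T)\,\mathbb E\varpi(\vartheta)\le2(2+S_T)(V(x)+V(y))^{1/2}. \tag{6.2}
$$

For $x,y\in\mathfrak B$, the coupling and Lemma 9 give
$$
d_t(x,y)\le Ce^{-\gamma t/3}+2\,\mathbb P(t<\varsigma'\le t+1)+\mathbb E\big[d_{t-\varsigma'}(u^1(\varsigma),u^2(\varsigma));\,\varsigma'\le t\big].
$$
Multiply by $\varpi(t)$, and use (6.2) and then (6.1). We find $S_T\le C+\frac12(2+S_T)$, so $S_T$ is bounded uniformly in $T$ and $f$. Hence
$$
d_t(x,y)\le C(V(x)+V(y))^{1/2}e^{-ct^\beta}\qquad(x,y\in H^1). \tag{6.3}
$$

### Passage to $H^1$

Write $u^x$ for the solution starting from $x$, and $u^0$ for the one starting from $0$. Let $\varepsilon(t)$ denote any bound of the form $CV(x)^Ce^{-ct^\beta}$.

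By (6.3) and Kantorovich duality, for each $t$ we can couple $u^x(t)$ and $u^0(t)$ so that $\mathbb E(1\wedge\|u^x(t)-u^0(t)\|)\le\varepsilon(t)$. By interpolation and (2.6),
$$
\mathbb E\|u^x(t)-u^0(t)\|_{H^{3/4}}^2\le\varepsilon(t). \tag{6.4}
$$
Itô's formula gives
$$\frac d{dt}\mathbb E\mathcal H(u^x)=-2\gamma\,\mathbb E\mathcal H(u^x)+\mathbb E\Psi(u^x).$$
Both $\Psi$ and $\mathcal H-\frac12\|\cdot\|_{H^1}^2$ are continuous polynomials on $H^{3/4}\subset L^4$. So (6.4) and (2.6) imply
$$\big|\mathbb E\|u^x(t)\|_{H^1}^2-\mathbb E\|u^0(t)\|_{H^1}^2\big|\le\varepsilon(t).$$
Subtracting the low frequencies, again by (6.4), we obtain for $L\ge1$
$$
\mathbb E\|Q_Lu^x(t)\|_{H^1}^2\le\mathbb E\|Q_Lu^0(t)\|_{H^1}^2+L^2\varepsilon(t).
$$

For large $t$, apply Lemma 3 with $n=\lceil t\rceil$ to $mu^0$, where $m(k)=\prod_l(1+in^{-500}k_l)$. With probability at least $1-e^{-n^\beta}$, we get $\|Q_Lu^0(t)\|_{H^1}\le n^{502}/L$. On the complementary event use (2.6).

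Take $L=e^{c't^\beta}$ with $c'$ small. Both high-frequency tails are then bounded by $\varepsilon(t)$ in mean square. By (6.4), so is $\|\Pi_L(u^x-u^0)(t)\|_{H^1}$. Interpolating with (2.6), we conclude that for each $p$,
$$
\mathcal W_p(P_t(x,\cdot),P_t(0,\cdot))\le\varepsilon(t).
$$

Integrate the $p$-th power of this inequality against $P_s(0,dx)$. By (2.6),
$$\mathcal W_p(P_{t+s}(0,\cdot),P_t(0,\cdot))\le Ce^{-ct^\beta}\quad\text{uniformly in }s.$$
So $P_t(0,\cdot)$ converges at this rate to a probability measure $\mu$, which is invariant by the Feller property. Every $P_t(x,\cdot)$ converges to $\mu$ at the asserted rate, and this also gives uniqueness. ∎

## 7. Proof of Theorem 1

**Parts (a) and (c).** By Theorem 2, it suffices to show that (E) implies $\theta$-saturation for every $\theta>1$.

By (E), any smooth function on $\mathbb T^d$ is a smooth function of the Hermitian matrix $(h_j\bar h_l)_{j,l\le j_*}$, defined on a cube containing the range of that matrix. Fix $\eta>0$ and $q$. By Jackson's theorem, for large $N$ the function is approximated within $N^{-q-2}$ on the cube by a polynomial of degree at most $N^\eta$. This polynomial is bounded on the cube, so its coefficients have $\ell^1$ norm at most $C^{N^\eta}$.

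Apply this to the finitely many functions $e^{\pm ix_l}$ and $\bar h_j/\sum_{l\le j_*}|h_l|^2$, and substitute into
$$
e^{i\xi\cdot x}=\sum_{j\le j_*}h_j\cdot\frac{\bar h_j}{\sum_{l\le j_*}|h_l|^2}\cdot\prod_{l=1}^d(e^{\pm ix_l})^{|\xi_l|}.
$$
We obtain monomials of order $O(N^{1+\eta})$, coefficients of $\ell^1$ norm $\exp(O(N^{1+\eta}))$, and error at most $N^{-q}$. Take $\eta<\theta-1$.

**Part (b).** The diagonal noise satisfies (1.2) when the modes are listed by increasing $|k|$. Monomials of order zero show that it is $\theta$-saturating for every $\theta>\alpha$. So it suffices to take $\alpha<\theta_*$.

For the finite family, fix $\eta=10^{-4}$ and an integer $J$ with $(1+\eta)^{-J}\le\eta$. Put $n_p=\lceil2^{(1+\eta)^p}\rceil$ for $p\ge0$, and
$$
g_r(s)=\sum_{p\equiv r\ (\mathrm{mod}\ J)}e^{-n_p^\eta}e^{in_ps}\qquad(0\le r<J).
$$
Take as profiles $1$, $e^{ix_l}$ and $g_r(x_l)$, for $l\le d$ and $r<J$. They satisfy (1.2). Since $1$ is a profile, every product of $k$ profiles or conjugate profiles is a monomial of order at most $k$.

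If $N^\eta\le n_p\le N$ and $r\equiv p\pmod J$, then
$$
e^{in_ps}=e^{n_p^\eta}\Big(g_r(s)-\sum_{p'<p,\ p'\equiv r}e^{-n_{p'}^\eta}(e^{is})^{n_{p'}}\Big)+O(e^{-n_p/4}),
$$
because $n_{p+J}^\eta\ge n_p/2$. The main term is a polynomial in the profiles of degree at most $2N^\eta$, with coefficients of $\ell^1$ norm at most $Ce^{N^\eta}$.

The number of such indices $p$ is bounded independently of $N$. By greedy division, every integer in $[0,N]$ can be written as $c_*+\sum_pc_pn_p$ over these indices, with nonnegative integers $c_p\lesssim N^\eta$ and $c_*\lesssim N^{2\eta}$.

Multiply the corresponding approximations, conjugating for negative frequencies. Each $e^{i\xi\cdot x}$ with $|\xi|_\infty\le N$ is then approximated by a polynomial of degree $O(N^{2\eta})$, with coefficients of $\ell^1$ norm $\exp(O(N^{2\eta}))$. The error is smaller than every power of $1/N$. So the noise is $3\eta$-saturating. Since $3\eta$ only serves as an upper bound here, the same estimates give $\theta$-saturation for every $\theta>2\eta$, and $2\eta<1/3500\le\theta_*$. Theorem 2 applies with $\beta=1$. ∎
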